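\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Co}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Global stability of all Lipschitz steady states in the classical Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every domain at zero temperature is a steady state of the one-phase Stefan problem without surface tension. Had\v zi\'c and Shkoller proved that smooth steady states are globally stable under smooth, non-degenerate perturbations. We prove that every bounded Lipschitz domain is globally stable, in every dimension and whatever its Lipschitz constant, under a scale-invariant condition weaker than smallness of the temperature in $L^\infty$. The interface remains a Lipschitz graph for all time and is smooth wherever it has moved. The temperature decays at the exact rate set by the limit domain. Conversely, a continuous graph that remains a graph under all small perturbations must be Lipschitz. The solution is classical at all positive times if the Lipschitz constant is at most $(d-1)^{-1/2}$, and this range is sharp.
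\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem formulation}
A liquid of temperature $p(t,x)\ge0$ occupies a region $\Omega(t)\subset\R^d$, $d\ge2$, and is surrounded by ice at temperature zero. Let $n$ be the outer normal to $\Gamma(t)=\partial\Omega(t)$ and $\mathcal V$ its normal velocity. The classical Stefan problem reads
\begin{equation}\label{E:stefan}
\begin{aligned}
&p_t-\Delta p=0&&\text{in }\Omega(t),\\
&p=0,\quad \mathcal V=-\partial_np&&\text{on }\Gamma(t),\\
&p(0,\cdot)=p_0,\quad\Omega(0)=\Omega .
\end{aligned}
\end{equation}
Throughout, $\Omega$ is a bounded connected open set whose boundary $\Gamma$ has measure zero. A \emph{datum} is a bounded function $p_0\ge0$ that vanishes outside $\Omega$ and has positive total heat
\[
m=\int_\Omega p_0\,dx .
\]

With $p\equiv0$, every $\Omega$ is a steady state. Had\v zi\'c and Shkoller \cite{HS2} showed that sufficiently smooth steady states are stable in a strong sense: the perturbed interface is described for all time by a small height function, forms no singularities, and converges. We determine how much regularity of $\Omega$ this kind of stability requires.

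\subsection{Notation}
We write $x=(x',x_d)$, $a^\pm=\max\{\pm a,0\}$, and $\fint$ for an average. For $\ell>0$ we put
\[
\Co_\ell=\{x:\ x_d\ge\ell|x'|\},\qquad S_\ell=\{e\in\Co_\ell:\ |e|=1\}.
\]
The heat semigroup on $\R^d$ is $e^{t\Delta}$, and $I_t=\int_0^te^{s\Delta}\,ds$. The first Dirichlet eigenvalue of $G$ is $\lambda_1(G)$. The constants $c,C>0$ may vary from line to line.

\subsection{The initial domain and the Duvaut variable}
An \emph{$L$-epigraph} is a set $U=\{x_d>\gamma(x')\}$, where $\gamma:\R^{d-1}\to\R$ is $L$-Lipschitz. A set is an $L$-epigraph in a ball if it agrees there with such a $U$. We call $\Omega$ an \emph{$(L,R)$-Lipschitz domain} if for each $z\in\Gamma$ there are orthonormal coordinates, the \emph{chart at $z$}, in which $\Omega$ is an $L$-epigraph in $B_{4R}(z)$. Every bounded Lipschitz domain is of this type. For a $C^1$ domain, $L$ can be taken arbitrarily small.

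We use the standard weak formulation of \eqref{E:stefan} in Duvaut's variable $w=\int_0^tp\,ds$, see \cite{Du,FrKi,Fr}:
\begin{equation}\label{E:obstacle}
\min\{w,\ w_t-\Delta w-f\}=0,\qquad w(0,\cdot)=0,\qquad f=p_0-\chi_{\R^d\setminus\Omega}.
\end{equation}
This problem has a unique solution which, on bounded time intervals, has bounded support and lies in $W^{2,1}_q$ for all $q<\infty$. In particular $w$ and $\nabla w$ are continuous. By the comparison principle, $w\le\bar w$ in a space-time cylinder if $\bar w\ge0$ and $\bar w_t-\Delta\bar w\ge f$ there, and $w\le\bar w$ on the parabolic boundary. Consequently $w$ is nondecreasing in $t$. We set $w=0$ for $t<0$ and define
\[
\Omega(t)=\{w(t)>0\},\qquad \Omega_\infty=\Omega(\infty)=\bigcup_{t>0}\Omega(t),\qquad \Gamma_\infty=\partial\Omega_\infty .
\]
The temperature is $p=w_t$ in $\{w>0\}$ and $p=0$ elsewhere. A classical solution of \eqref{E:stefan} agrees with this one as long as it exists.

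Let $0<t_0<\infty$ and $x_0\in\Gamma(t_0)\setminus\Gamma$. The point $(t_0,x_0)$ is \emph{regular} if near it, after a rotation in $x$, we have $\{w>0\}=\{x_d>\psi(t,x')\}$ with $\psi\in C^\infty$, the function $w$ is $C^\infty$ up to the graph, and \eqref{E:stefan} holds pointwise. Otherwise it is \emph{singular}.

\subsection{The smallness condition on $p_0$}
We measure the datum by its maximal function on the ice:
\[
[p_0]=\sup_{x\notin\Omega,\ r>0}\ \fint_{B_r(x)}p_0 .
\]
This number is invariant under the scaling $p(t,x)\mapsto p(r^2t,rx)$ of \eqref{E:stefan}. We have $[p_0]\le\|p_0\|_{L^\infty}$ and $m\le C(\operatorname{diam}\Omega)^d[p_0]$. The temperature may be arbitrarily high in places while $[p_0]$ is small.

\subsection{Main results}

\begin{theorem}\label{T:main}
Let $0<L<L'<\infty$. There is $\epsilon_0=\epsilon_0(d,L,L')>0$ such that the following holds whenever $\Omega$ is an $(L,R)$-Lipschitz domain and
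\begin{equation}\label{E:small}
[p_0]\le\epsilon_0,\qquad m\le\epsilon_0R^d .
\end{equation}
\begin{enumerate}
\item[(a)] For all $z\in\Gamma$ and $0<t\le\infty$, the set $\Omega(t)$ is an $L'$-epigraph in $B_R(z)$, in the chart at $z$. It contains $\Omega$ and lies within distance $C(d)m^{1/d}$ of $\Omega$.
\item[(b)] There are no singular points, and $\Gamma_\infty\setminus\Gamma$ is real analytic.
\item[(c)] Let $\lambda=\lambda_1(\Omega_\infty)$ and let $\varphi>0$ be the normalized eigenfunction. There are $a,\kappa>0$ such that, as $t\to\infty$,
\[
\|e^{\lambda t}p(t)-a\varphi\|_{L^\infty}=O(e^{-\kappa t}),\qquad e^{\lambda t}|\Omega_\infty\setminus\Omega(t)|\to a\int\varphi .
\]
The Hausdorff distance between $\Gamma(t)$ and $\Gamma_\infty$ is $O(e^{-\lambda t/2})$.
\item[(d)] If $L\le(d-1)^{-1/2}$, then $\Gamma(t)\cap\Gamma=\emptyset$ for all $t>0$, so the solution is classical and $C^\infty$ for all $t>0$. For every $k$ we have $\|p(t)\|_{C^k(\overline{\Omega(t)})}=O(e^{-\lambda t})$, and $\Gamma(t)\to\Gamma_\infty$ in $C^k$ at the rate $O(e^{-\lambda t})$.
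\end{enumerate}
\end{theorem}

The Lipschitz hypothesis cannot be weakened.

\begin{theorem}\label{T:converse}
Let $B$ be a ball centered at $0\in\Gamma$, and let $\Omega\cap B=\{x_d>\gamma(x')\}\cap B$ with $\gamma$ continuous. Let $\epsilon>0$. Suppose that for every datum $p_0\in C_c^\infty(\Omega)$ with $p_0\le\epsilon$, and every $t>0$, the set $\Omega(t)\cap B$ is the part of $B$ above the graph of some function of $x'$. Then $\gamma$ is Lipschitz near $0$, with a constant depending only on $d$ and $\epsilon$.
\end{theorem}

The proof of Theorem \ref{T:main}(a) uses one chart at a time. Hence \emph{a continuous graph remains locally a graph, for all time and all small temperatures, if and only if it is locally Lipschitz.}

When $L$ is small, the temperature need not be small.

\begin{theorem}\label{T:hot}
Let $N>0$, $L'=16\sqrt{d(N+1)}$ and $L\le1/L'$. There is $m_0=m_0(d,N)>0$ such that {\rm(a)--(d)} hold whenever $\Omega$ is an $(L,R)$-Lipschitz domain, $p_0\le N$ and $m\le m_0R^d$. In particular, on a $C^1$ domain any bound $N$ is allowed.
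\end{theorem}

The remaining restrictions are needed as well.

\begin{proposition}\label{P:sharp}\leavevmode
\begin{enumerate}
\item[(i)] If $\overline\Omega$ is not convex, some datum in $C_c^\infty(\Omega)$ produces a singular point.
\item[(ii)] For each $L>0$ there is $N(L)<\infty$, with $N(L)\to0$ as $L\to\infty$, with the following property. If $\Omega$ agrees with $\{x_d>-L|x'|\}$ near $0$, there are data $p_0\le N(L)$, supported in arbitrarily small balls, that produce singular points.
\item[(iii)] There are a $C^1$ domain and smooth data tending to zero in every $L^q$, $q<\infty$, each of which produces a singular point.
\item[(iv)] If $0\in\Gamma$ and $\Omega\cap B_r\subset\Co_L$ with $L>(d-1)^{-1/2}$, then $0\in\Gamma(t)$ for all $t\le\infty$ whenever $\|p_0\|_{L^\infty}$ is small enough.
\end{enumerate}
\end{proposition}

Thus $\epsilon_0$ must depend on $L$, no $L^q$ norm with $q<\infty$ can replace $[p_0]$, and the range of $L$ in (d) is optimal. Our $\epsilon_0$ comes from a compactness argument, and we do not determine its size.

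\begin{remark}
The main theorem of \cite{HS2} assumes a smooth domain, compatibility conditions, and a quantitative Rayleigh--Taylor condition. It also requires an $H^6$-type energy to be below $\epsilon_0/F(K)$, where $K=\|p_0\|_{H^4}/\|p_0\|_{L^2}$ and $F$ grows faster than exponentially. Theorem \ref{T:main} removes all of these assumptions, and part (d) covers every $C^1$ steady state. The decay rate $\lambda_1(\Omega)-O(\epsilon_0)$ of \cite{HS2} is identified as $\lambda_1(\Omega_\infty)$. We do not estimate high norms of the interface down to $t=0$, as \cite{HS2} does; for our data they may be infinite there.
\end{remark}

\begin{remark}
By Lemma \ref{L:basic}(v), $\Omega_\infty$ is the positivity set of the compactly supported solution of $\min\{w_\infty,-\Delta w_\infty-f\}=0$. So $\lambda$ can be computed from the data. This description of the limit, as a mesa or partial balayage, is known; see \cite{GuSa,BCQ}.
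\end{remark}

\subsection{Prior work}
Global stability was proved by weighted energy estimates for nearly spherical domains in \cite{HS1}, for general smooth domains in \cite{HS2}, and for two phases in \cite{HNS}. For rough initial interfaces the closest result is that of Choi and Kim \cite{ChKi10}, who obtain smoothness for a short time when the Lipschitz constant is small. Paiano and Velichkov \cite{PaVe} recently showed, for arbitrary open sets, that the phases stay near their initial position when the total heat is small. That result does not address the regularity or topology of the interface. Lemma \ref{L:basic}(iv) contains a one-phase version of it.

The local theory \cite{Ca77,KiNi,ACS} yields smoothness once a density or Lipschitz condition on the evolving interface is known, and the singular set is analyzed in \cite{FRS}. Such conditions have been verified globally in star-shaped configurations \cite{FrKi} and, by reflection, outside the convex hull of the initial domain \cite{Ma,DMW}. For the Hele-Shaw flow of a graph, Lipschitz bounds are preserved by comparison with translates; see \cite{AlKo}. That argument is not available here, because $p_0$ has no monotonicity.

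Waiting times at corners, and the role of the critical opening, go back to \cite{KLV,ChKi06}. We include proofs of the two statements of this kind that we need, Lemma \ref{L:move} and Proposition \ref{P:sharp}(iv).

\subsection{Methodology}
At each fixed time, $w$ solves
\[
\Delta w=\chi_{\{w>0\}\setminus\Omega}+(p-p_0),
\]
and the last term is small on average in every ball centered in the ice. Time therefore enters only as a parameter, and no lower bound on $-\partial_np$ is needed.

The error $p-p_0$ is equally large at all scales, so its effect could accumulate. To prevent this we follow the \emph{monotonicity defect}, a scaled $L^1$ norm of $(\partial_ew)^-$ for $e$ in a cone. When the error is absent, $(\partial_ew)^-$ is subharmonic. We show that a small defect is then halved on passing to a fixed smaller scale, with no loss in the cone. This gain absorbs the error. We iterate down to the distance between the given free boundary point and $\Omega$. At that scale a classical maximum principle argument turns approximate monotonicity into exact monotonicity.

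\subsection{Plan of the paper}
Section \ref{S:basic} contains the a priori bounds and the results that we quote. Section \ref{S:defect} carries out the iteration. Theorems \ref{T:main} and \ref{T:hot} are proved in Section \ref{S:proof}. Theorem \ref{T:converse} and Proposition \ref{P:sharp} are proved in Section \ref{S:sharp}.

\section{A priori bounds and the equation at a fixed time}\label{S:basic}

\subsection{Basic estimates}
We often use the standard \emph{nondegeneracy} property. If $u\ge0$ is continuous, $\Delta u\ge1$ in $\{u>0\}\cap B_r(x)$, and $x\in\overline{\{u>0\}}$, then
\begin{equation}\label{E:nondeg}
\sup_{B_r(x)}u\ge\frac{r^2}{2d}.
\end{equation}
It follows from the maximum principle for $u-|\cdot-y|^2/(2d)$, with $y\in\{u>0\}$ tending to $x$.

\begin{lemma}\label{L:basic}
The following hold for every datum and every $0<t<\infty$, with $C=C(d)$.
\begin{enumerate}
\item[(i)] $\Omega\subset\Omega(t)$, $\ I_tf\le w(t)\le I_tp_0$, and $p(t)\le e^{t\Delta}p_0$.
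\item[(ii)] $p$ is positive and caloric in $\{w>0\}$, and
\begin{equation}\label{E:slice}
\Delta w(t)=\chi_{\Omega(t)\setminus\Omega}+p(t)-p_0,\qquad |\Omega(t)\setminus\Omega|+\int p(t)=m .
\end{equation}
\item[(iii)] If $x\notin\Omega$ and $r>0$, then $p(t,x)\le[p_0]$ and $\fint_{B_r(x)}p(t)\le[p_0]$.
\item[(iv)] $\int_{B_r(x)}|\nabla w(t)|\le Cmr$ for every ball, and $\dist(x,\Omega)\le Cm^{1/d}$ for $x\in\Omega(t)$.
\item[(v)] As $t\to\infty$, $w(t)$ converges in $C^1$ to a function $w_\infty$ with $\{w_\infty>0\}=\Omega_\infty$ and $\Delta w_\infty=\chi_{\Omega_\infty\setminus\Omega}-p_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In $\Omega$ we have $w_t-\Delta w\ge p_0$, so $w>0$ there by the strong maximum principle. Hence
\[
w_t-\Delta w=f\chi_{\{w>0\}}=p_0-\chi_{\Omega(t)\setminus\Omega}\quad\text{a.e.},
\]
and Duhamel's formula gives the bounds for $w$. Since $\Omega(t)$ increases, $w(t+h)-w(t)$ is subcaloric for $h>0$. It is therefore at most $e^{t\Delta}I_hp_0$. Divide by $h$ and let $h\to0$.

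(ii) The function $p$ is caloric in $\{w>0\}$ because $f$ does not depend on $t$. By (i), $|\Delta w|\le1+\|p_0\|_{L^\infty}$ a.e., and by continuity this bound holds on every time slice. Thus $w(t)\in W^{2,q}$ for every $t$. The first identity in \eqref{E:slice} holds in $\Omega(t)$ because $w$ and $p$ are continuous in $\{w>0\}$. On $\{w(t)=0\}$ both sides vanish a.e. Integration gives the second identity.

Suppose $p(t,x)=0$ with $x\in\Omega(t)$. Then $p(t)$ vanishes on the component of $\Omega(t)$ containing $x$. This component meets $\Omega$, since otherwise $w(t)$ would be subharmonic in it with zero boundary values. So $p=0$ in $(0,t]\times\Omega$, which contradicts $\Omega\subset\Omega(t)$.

(iii) The heat kernel and its convolution with $\chi_{B_r}/|B_r|$ are radial nonincreasing probability densities. They are therefore mixtures of normalized indicators of balls, and (i) gives the claim.

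(iv) By \eqref{E:slice}, $\|\Delta w(t)\|_{L^1}\le2m$. The first bound follows by integrating
\begin{equation}\label{E:riesz}
|\nabla w(t,x)|\le C\int|x-y|^{1-d}|\Delta w(t,y)|\,dy .
\end{equation}
Now let $x\in\Omega(t)$ and $r=\dist(x,\Omega)$. We may assume $|B_r|\ge2m$. Then $w(t)$ is subharmonic in $B_r(x)$ and vanishes on half of this ball. The Poincar\'e and mean value inequalities give $w(t)\le Cmr^{2-d}$ in $B_{r/2}(x)$. By \eqref{E:nondeg}, $r^d\le Cm$.

(v) The functions $w(t)$ increase, are supported in a fixed bounded set, and have uniformly bounded Laplacians. Also $p(t)\to0$ uniformly, by (i). Pass to the limit in \eqref{E:slice}.
\end{proof}

The next lemma is a well-known device of Alt and Caffarelli; see \cite{Fr}.

\begin{lemma}\label{L:alt}
Let $B_\rho(x_1)\cap\Omega=\emptyset$ and $Q=(t_1-\rho^2,t_1]\times B_\rho(x_1)$. Let $F\in C(\overline Q)$ be supercaloric in $Q\cap\{w>0\}$ and vanish where $w=0$. If $F-w\ge-\rho^2/(2d+1)$ in $\overline Q$, then $F\ge w$ at $(t_1,x_1)$.
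\end{lemma}

\begin{proof}
The function $F-w+(|x-x_1|^2+t_1-t)/(2d+1)$ is supercaloric in $Q\cap\{w>0\}$ and nonnegative on the parabolic boundary of this set.
\end{proof}

\subsection{Results quoted from the literature}
\begin{enumerate}
\item[(R1)] (\cite{Ca77,KiNi}; see also \cite[Theorem 3.1]{FRS}.) Let $x_0\in\Gamma(t_0)\setminus\Gamma$, and suppose that $\{w(t_0)=0\}$ has positive lower density at $x_0$. If $0<t_0<\infty$, then $(t_0,x_0)$ is regular. If $t_0=\infty$, then $\Gamma_\infty$ is analytic near $x_0$ and $w_\infty$ is smooth up to it.
\item[(R2)] (\cite{Ca87}; see also \cite[Chapter 11]{CaSa}.) Let $U$ be an $M$-epigraph with $0\in\partial U$. Let $h\ge0$ be harmonic in $U\cap B_1$ and vanish continuously on $\partial U\cap B_1$. Then $\partial_dh\ge0$ in $U\cap B_c$, where $c=c(d,M)>0$.
\item[(R3)] Let $v_1$ and $v_2>0$ be bounded and caloric in the part $\{x_d>\psi(t,x')\}$ of a parabolic cylinder centered on the graph, and let them vanish continuously on the graph. If the parabolic Lipschitz constant of $\psi$ is at most $c(d)$, then $v_1/v_2$ lies in the parabolic H\"older space $C^{1/2}_{\rm par}$ in the cylinder of half the size \cite[Theorem 1.1]{To}. If $\psi\in C^\beta_{\rm par}$ with $\beta>1$ not an integer, and $v_2\ge c\,(x_d-\psi)$, then $v_1/v_2\in C^\beta_{\rm par}$ there \cite[Theorem 1.3]{Ku}. The estimates depend only on $d$, $\beta$, the size of the cylinder, the norm of $\psi$, $\sup|v_i|$, and the lower bound for $v_2$. In the first case this lower bound is needed at one interior point only.
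\end{enumerate}

\section{The monotonicity defect and its propagation across scales}\label{S:defect}

\subsection{The rescaled problem}
Fix $0<L<L'$ and put
\[
\ell=\frac{L+L'}2,\qquad\rho_0=\frac1{16(1+L)},\qquad \Z=\{|x'|<\rho_0,\ |x_d|<\tfrac12\}\subset B_{3/4},\qquad A=\tfrac38e_d .
\]
Let $\mathcal U$ be the class of $L$-epigraphs $U=\{x_d>\gamma(x')\}$ with $0\le\gamma(0)\le\theta$. Here $\theta=\theta(d,L,L')\in(0,\rho_0/2)$ is so small that, for all $U\in\mathcal U$ and $e\in S_\ell$:
\begin{enumerate}
\item[($\theta1$)] $\frac12\rho_0e\in U$;
\item[($\theta2$)] if $h\ge0$ is continuous in $\Z$, harmonic in $U\cap\Z$ and zero in $\Z\setminus U$, then $\partial_eh\ge0$ in $U\cap B_\theta$.
\end{enumerate}
Condition ($\theta1$) can be met because $e_d-L|e'|\ge c(L,\ell)>0$ on $S_\ell$. For the same reason, $U$ is a Lipschitz epigraph in each direction $e\in S_\ell$, with a constant depending only on $L$ and $\ell$. So ($\theta2$) follows from (R2), applied in $B_{\rho_0}(\gamma(0)e_d)$.

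Note that $\gamma\le1/16$ for $|x'|\le\rho_0$. Hence $U\cap\Z$ is connected, and $\Z\cap\{x_d\ge1/4\}$ lies in $U$ at a distance from $\partial U$ that is bounded below.

\begin{definition}
Let $\epsilon\ge0$. An \emph{$\epsilon$-solution} is a pair $(u,U)$ with $U\in\mathcal U$, $u\in C^1(B_2)$, $u\ge0$, $u(0)=0$, and
\[
\Delta u=\chi_{\{u>0\}\setminus U}+g\quad\text{in }B_2 .
\]
Here $g$ is bounded, $0\le g\le\epsilon$ outside $U$, and $\fint_{B_s}|g|\le2\epsilon$ for $0<s\le2$. The \emph{defect} of $u$ at scale $r$ is
\[
\D(u,r)=\sup_{e\in S_\ell}\ r^{-d-1}\int_{B_r}(\partial_eu)^- .
\]
\end{definition}

\begin{lemma}\label{L:compact}
Let $(u_k,U_k)$ be $\epsilon_k$-solutions with $\epsilon_k\to0$. There is a $0$-solution $(u,U)$ such that, along a subsequence, $\gamma_k\to\gamma$ locally uniformly and $u_k\to u$ in $W^{1,1}_{\rm loc}(B_2)$ and in $C^1_{\rm loc}(B_2\setminus\overline U)$. On each compact subset of the interior of $\{u=0\}\setminus\overline U$, we have $u_k=0$ for large $k$. If all $\epsilon_k$ are zero, the convergence is in $C^1_{\rm loc}(B_2)$.
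\end{lemma}

\begin{proof}
Since $u_k(0)=0$,
\begin{equation}\label{E:growth}
\fint_{\partial B_s}u_k=\int_0^s\frac1{|\partial B_\sigma|}\int_{B_\sigma}\Delta u_k\,dx\,d\sigma\le Cs^2,\qquad 0<s<2 .
\end{equation}
So $u_k$ and $\Delta u_k$ are bounded in $L^1(B_2)$, which gives compactness in $W^{1,1}_{\rm loc}$. The convergence is in $C^1_{\rm loc}$ wherever $\Delta u_k$ is locally uniformly bounded.

The limit satisfies $0\le\Delta u\le1$, with $\Delta u=0$ in $U$ and $\Delta u=1$ in $\{u>0\}\setminus\overline U$. As $u\in W^{2,q}_{\rm loc}$, we also have $\Delta u=0$ a.e.\ on $\{u=0\}$. By \eqref{E:growth}, $\fint_{B_s}u\le Cs^2$, so $u(0)=0$. The assertion about the vanishing of $u_k$ follows from \eqref{E:nondeg}.
\end{proof}

\subsection{Improvement of the defect}
Let $(u,U)$ be a $0$-solution and $e\in S_\ell$. In $\{u>0\}$ we have $\Delta\partial_eu=-\partial_e\chi_U\le0$, while $\nabla u=0$ on $\{u=0\}$. Therefore
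\begin{equation}\label{E:subh}
\partial_eu\text{ is superharmonic in }\{u>0\},\qquad(\partial_eu)^-\text{ is subharmonic in }B_2 .
\end{equation}

\begin{lemma}\label{L:strict}
Let $(u,U)$ be a $0$-solution with $\D(u,1)=0$. Then either $u\equiv0$ in $\Z$, or $u>0$ in $U\cap\Z$. Moreover, $\partial_eu>0$ in $\{u>0\}\cap\Z$ for every $e\in S_\ell$.
\end{lemma}

\begin{proof}
If $u(A)=0$, the nonnegative harmonic function $u$ vanishes in $U\cap\Z$. Since $\partial_du\ge0$, it then vanishes in $\Z$.

Otherwise $u>0$ in $U\cap\Z$. The set $\{u>0\}\cap\Z$ is connected, because one can move upwards in it until $U$ is reached. By \eqref{E:subh}, $\partial_eu$ is either positive on this set or zero throughout $\Z$. The second case is impossible, since $u(0)=0<u(\rho_0e/2)$ by ($\theta1$).
\end{proof}

The following lemma is the main step.

\begin{lemma}\label{L:improve}
There is $\eta_0=\eta_0(d,L,L')>0$ such that, for $0<\eta\le\eta_0$, every $0$-solution with $\D(u,1)\le\eta$ satisfies $\D(u,\theta)\le\eta/2$.
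\end{lemma}

\begin{proof}
Otherwise there are $\eta_k\to0$, $0$-solutions $(u_k,U_k)$ with $\D(u_k,1)\le\eta_k$, and directions $\xi_k\in S_\ell$ such that
\[
v_k=\eta_k^{-1}(\partial_{\xi_k}u_k)^-\quad\text{satisfies}\quad\int_{B_\theta}v_k\ge\tfrac12\theta^{d+1}.
\]
By \eqref{E:subh} and the mean value inequality,
\begin{equation}\label{E:sup}
v_k\le C\quad\text{and}\quad\partial_du_k\ge-C\eta_k\qquad\text{in }\Z .
\end{equation}
We reach a contradiction by showing that $v_k\to0$ a.e.\ in $B_\theta$ along a subsequence. We may assume that $\xi_k\to e\in S_\ell$ and that $(u_k,U_k)\to(u,U)$ as in Lemma \ref{L:compact}. Then $\D(u,1)=0$.

\emph{Case 1: $u\not\equiv0$ in $\Z$.} At each point of $\{u>0\}\cap\Z$ we have $\partial_eu>0$ by Lemma \ref{L:strict}, so $v_k=0$ there for large $k$. By the same lemma, interior points of $\{u=0\}\cap\Z$ lie outside $\overline U$. Hence $u_k$ vanishes near each of them for large $k$. The remaining points form the set $\partial\{u>0\}\cap\Z$. Since $u$ is monotone in all directions of $S_\ell$, this set lies on a Lipschitz graph and has measure zero.

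\emph{Case 2: $u\equiv0$ in $\Z$.} Put $M_k=u_k(A)+\eta_k$ and $h_k=u_k/M_k$. Harnack's inequality gives $u_k\le Cu_k(A)$ on $\Z\cap\{x_d\ge1/4\}$. Integrating the second bound in \eqref{E:sup} along vertical lines, we get $0\le h_k\le C$ in all of $\Z$.

Each $h_k$ is subharmonic in $\Z$ and harmonic in $U_k\cap\Z$. By Lemma \ref{L:compact}, it vanishes on any given compact subset of $\Z\setminus\overline U$ once $k$ is large. So a subsequence converges in $C^1_{\rm loc}(\Z\setminus\partial U)$ to a bounded function $h\ge0$ that is harmonic in $U\cap\Z$ and zero in $\Z\setminus\overline U$. Set $h=0$ on $\partial U$.

The sub-mean value inequality at points of $U$ passes to the limit. Also, the complement of $U$ fills a fixed fraction of every ball centered on $\partial U$. Thus, for $y\in\partial U\cap\Z$, small $r$, and $x\in U\cap B_r(y)$,
\[
h(x)\le\fint_{B_{2r}(x)}h\le(1-c)\sup_{B_{3r}(y)}h .
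\]
It follows that $h$ is continuous in $\Z$.

If $h\equiv0$, then $u_k(A)/M_k\to0$, so $M_k/\eta_k\to1$. Hence $v_k\le2|\nabla h_k|\to0$ in $\Z\setminus\partial U$.

If $h\not\equiv0$, then $h>0$ in $U\cap\Z$, and $\partial_eh\ge0$ in $U\cap B_\theta$ by ($\theta2$). Since $h(0)=0<h(\rho_0e/2)$, the harmonic function $\partial_eh$ is not identically zero in the connected set $U\cap\Z$. By the strong maximum principle and analyticity, it is positive in $U\cap B_\theta$. So at each point of $B_\theta\setminus\partial U$ we have $v_k=0$ for large $k$.
\end{proof}

\begin{corollary}\label{C:step}
For each $\eta\in(0,\eta_0]$ there is $\epsilon(\eta)>0$ such that every $\epsilon(\eta)$-solution with $\D(u,1)\le\eta$ satisfies $\D(u,\theta)\le\eta$.
\end{corollary}

\begin{proof}
The defect is continuous under convergence in $W^{1,1}(B_1)$. If the claim failed, Lemma \ref{L:compact} would give a $0$-solution with $\D(u,1)\le\eta\le\D(u,\theta)$, contrary to Lemma \ref{L:improve}.
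\end{proof}

\subsection{A cone of ice at every boundary point}

\begin{proposition}\label{P:cone}
There is $\epsilon_0=\epsilon_0(d,L,L')>0$ with the following property. Let $z\in\Gamma$, let $\Omega$ be an $L$-epigraph in $B_{4R}(z)$, and let \eqref{E:small} hold. If $0<t<\infty$ and $x_0\in\Gamma(t)\cap B_R(z)$, then $w(t)$ vanishes on $(x_0-\Co_{L'})\cap B_r(x_0)$ for some $r>0$.
\end{proposition}

\begin{proof}
Translate $x_0$ to the origin. Let $\gamma$ describe $\Omega$ in the chart, and put $\delta=\gamma(0)\ge0$. Set
\[
r_j=\theta^jR,\qquad u^{(j)}(x)=r_j^{-2}w(t,r_jx).
\]
Call $j\ge0$ \emph{admissible} if $\delta\le\theta r_j$. For admissible $j$, the function $u^{(j)}$ and the rescaled epigraph form an $\epsilon_0$-solution, by \eqref{E:slice} and Lemma \ref{L:basic}(iii).

For small $\epsilon_0$, Lemma \ref{L:basic}(iv) shows that $j=0$ is admissible and that $\D(u^{(0)},1)\le CmR^{-d}\le C\epsilon_0$. Moreover, $\D(u^{(j+1)},1)=\D(u^{(j)},\theta)$. Given $\eta\in(0,\eta_0]$, Corollary \ref{C:step} and induction therefore yield
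\begin{equation}\label{E:allscales}
\D(u^{(j)},1)\le\eta\quad\text{for all admissible }j,
\end{equation}
as soon as $\epsilon_0$ is small in terms of $\eta$, $d$, $L$ and $L'$.

Suppose that the proposition fails for a sequence of solutions, times and points, with $\epsilon_0=\epsilon_k\to0$. For each $k$ we choose an admissible $j$ below and write $u_k=u^{(j)}$. By Lemma \ref{L:compact} and \eqref{E:allscales}, a subsequence converges to a $0$-solution $(u,U)$ with $\D(u,1)=0$. We may assume that one of the following cases holds for all $k$.

\emph{Case 1: $\delta=0$.} Every $j$ is admissible. Since the conclusion fails, we can choose $j$ and $y_k\in-\Co_{L'}$ with $\theta^2\le|y_k|\le\theta$ and $u_k(y_k)>0$. We may assume $y_k\to y$. As $u(0)=0$ and $\D(u,1)=0$, the function $u$ vanishes on $(-\Co_\ell)\cap B_1$. Because $L<\ell<L'$, the point $y$ is interior to this set and lies outside $\overline U$. By Lemma \ref{L:compact}, $u_k(y_k)=0$ for large $k$, a contradiction.

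\emph{Case 2: $\delta>0$.} Take the last admissible $j$, so that $\theta^2<\delta/r_j\le\theta$. With $\rho=\theta^2/(4+4L)$, the ball $B_{4\rho}\subset\Z$ is disjoint from $U$ and from all $U_k$. Consider the parabolic rescalings
\[
w_k(s,x)=r_j^{-2}w(t+r_j^2s,r_jx).
\]
In $B_{4\rho}$ they satisfy $0\le\partial_sw_k\le\epsilon_k$ and $0\le\Delta w_k\le1+\epsilon_k$ for all $s$. Hence $w_k(s)\to u$ in $C^1(\overline B_{2\rho})$, uniformly for $|s|\le1$.

Let $\sigma=\rho^2/(4d+2)$. By Lemma \ref{L:strict}, $\partial_eu$ has a positive lower bound on the compact set $\{u\ge\sigma\}\cap\overline B_{2\rho}$, uniformly in $e\in S_\ell$. It is nonnegative on the rest of $\overline B_{2\rho}$. So there is $K>0$ with $K\partial_eu-u\ge-\sigma$ in $\overline B_{2\rho}$. For large $k$ this gives
\[
K\partial_ew_k-w_k\ge-2\sigma\quad\text{in }[-1,0]\times\overline B_{2\rho},\qquad e\in S_\ell .
\]
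Lemma \ref{L:alt}, with $F=K\partial_ew_k$, shows that $\partial_eu_k\ge0$ in $B_\rho$ for all $e\in S_\ell$. Since $u_k(0)=0$, the function $u_k$ vanishes on $(-\Co_\ell)\cap B_\rho$. This is again a contradiction.
\end{proof}

\section{Motion of the interface, decay, and proof of the stability theorems}\label{S:proof}

\subsection{Absence of waiting times}
Let $\ell_*=(d-1)^{-1/2}$.

\begin{lemma}\label{L:move}
Let $0\in\Gamma$, and suppose that $\Omega$ contains the interior of $\Co_{\ell_*}$ near $0$. Then $0\in\Omega(t)$ for every datum and every $t>0$.
\end{lemma}

\begin{proof}
For $\ell>0$ let $H_\ell$ be a positive homogeneous harmonic function in the interior of $\Co_\ell$ that vanishes on $\partial\Co_\ell$, and let $\nu$ be its degree. We have $H_{\ell_*}=(d-1)x_d^2-|x'|^2$. Hence $\nu<2$ for $\ell<\ell_*$.

\emph{Claim.} If $0<s_1<s_2$ and $\Omega(s_1)$ contains the interior of $\Co_\ell\cap B_r$, then $w(s_2)\ge cH_\ell$ in $\Co_\ell$ near $0$.

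To see this, let $s_3=(s_1+s_2)/2$ and choose $\rho<r$ with $\rho^2\le s_2-s_3$. The function
\[
\Psi(s,x)=H_\ell(x)\big(|x|^2-\rho^2+2(d+2\nu)(s-s_3)\big)
\]
is caloric in $(s_3,s_2]\times(\Co_\ell\cap B_\rho)$. It is nonpositive on the parabolic boundary, except where $|x|=\rho$. There $p\ge cH_\ell$, by the positivity of $p$ and the Hopf lemma. So $p\ge c\Psi$ throughout, and integration in $s$ proves the claim.

Now suppose that $w(t,0)=0$ for some $t>0$. Since $w\ge0$ and $\Delta w$ is bounded, Harnack's inequality gives
\begin{equation}\label{E:quad}
w(t/2,x)\le w(t,x)\le C|x|^2 .
\end{equation}
The rescalings $r^{-2}w(t/2,r\,\cdot)$ are thus precompact in $C^1_{\rm loc}$ as $r\to0$. By the claim, each limit $u$ satisfies $u\ge cH_{\ell_*}$ in $\Co_{\ell_*}$. Then $u>0$ on the closed cap $S_{\ell_*}$: a zero of $u\ge0$ is a critical point, whereas $H_{\ell_*}$ has a positive inner normal derivative on the edge of the cap.

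By compactness, $\Omega(t/2)$ contains the interior of $\Co_\ell$ near $0$ for some $\ell<\ell_*$. The claim now gives $w(t)\ge cH_\ell$ with $\nu<2$, contradicting \eqref{E:quad}.
\end{proof}

\subsection{Convergence to the steady state}

\begin{proposition}\label{P:decay}
Let $\Omega$ be an $(L,R)$-Lipschitz domain and let $m\le c(d)R^d$. If conclusion {\rm(a)} of Theorem \ref{T:main} holds for some $L'$, then so do {\rm(b)}, {\rm(c)} and {\rm(d)}.
\end{proposition}

\begin{proof}
By Lemma \ref{L:basic}(iv), each point of $\overline{\Omega_\infty}\setminus\Omega$ is within $R/4$ of $\Gamma$. So all the sets $\Omega(t)$, $t\le\infty$, are Lipschitz domains. They are connected, by the proof of Lemma \ref{L:basic}(ii). Part (b) follows from (R1). In the rest of the proof, constants may depend on the solution.

\emph{Step 1: upper bounds.} Let $P_t$ be the Dirichlet heat semigroup of $\Omega_\infty$. Since $w$ vanishes outside $\Omega_\infty$, the proof of Lemma \ref{L:basic}(i) gives $p(t)\le P_tp_0$. By boundary H\"older regularity in Lipschitz cylinders, there is $\alpha>0$ with
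\begin{equation}\label{E:upper}
p(t,x)\le P_tp_0(x)\le Ce^{-\lambda t}\dist(x,\Gamma_\infty)^\alpha,\qquad t\ge2,\ x\in\overline{\Omega_\infty}.
\end{equation}
In particular, $0\le w_\infty-w(t)\le Ce^{-\lambda t}$. By \eqref{E:nondeg} for $w_\infty$, every point of $\overline{\Omega_\infty}$ is within $Ce^{-\lambda t/2}$ of $\Omega(t)$.

Let $x\in\overline{\Omega_\infty}\setminus\Omega(t)$. In the chart at a nearest point of $\Gamma$, (a) shows that $\dist(x-se_d,\Omega(t))\ge cs$ for $s\le R/4$. Hence $x-se_d\notin\Omega_\infty$ for $s=C'e^{-\lambda t/2}$ and $t$ large. Therefore
\begin{equation}\label{E:layer}
\dist(x,\Gamma_\infty)\le Ce^{-\lambda t/2}\quad\text{for }x\in\overline{\Omega_\infty}\setminus\Omega(t).
\end{equation}
These two distance bounds give the Hausdorff estimate in (c).

\emph{Step 2: the profile.} For $t\ge s\ge2$, the difference $P_{t-s}p(s)-p(t)$ is bounded in absolute value by $P_tp_0$. By \eqref{E:upper} and \eqref{E:layer}, it is $O(e^{-(\lambda+\kappa_1)s})$ outside $\Omega(s)$, where $\kappa_1=\alpha\lambda/2$. In $(s,\infty)\times\Omega(s)$ it is caloric with zero initial values. Since $P_tp_0$ is continuous, the maximum principle gives
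\begin{equation}\label{E:duhamel}
\|P_{t-s}p(s)-p(t)\|_{L^\infty}\le Ce^{-(\lambda+\kappa_1)s}.
\end{equation}
Thus $q_n=e^{\lambda n}p(n)$ satisfies $q_{n+1}=e^\lambda P_1q_n+O(e^{-\kappa_1n})$ in $L^\infty$. By the spectral gap, $e^{\lambda n}P_n$ converges exponentially fast, as an operator on $L^\infty(\Omega_\infty)$, to the orthogonal projection onto $\varphi$. Sum the recursion, and use \eqref{E:duhamel} for non-integer times. We obtain $e^{\lambda t}p(t)=a\varphi+O(e^{-\kappa t})$ with $a\ge0$ and $\kappa>0$.

Choose a smooth domain $G\Subset\Omega_\infty$ with $\lambda_1(G)<\lambda+\kappa$. For some $s$ we have $\overline G\subset\Omega(s)$, and so $p(s)\ge c$ on $G$. Comparison with the first eigenfunction of $G$ gives $\|p(t)\|_{L^\infty}\ge ce^{-\lambda_1(G)t}$ for $t\ge s$. This excludes $a=0$. Finally, $|\Omega_\infty\setminus\Omega(t)|=\int p(t)$ by \eqref{E:slice}. This proves (c).

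\emph{Step 3: higher norms.} Let $L\le\ell_*$. Lemma \ref{L:move} gives $\overline\Omega\subset\Omega(t)$ for $t>0$. By (b), the solution is smooth for $t>0$ and $\Gamma_\infty$ is analytic. It remains to find bounds that are uniform for large $t$.

Take a point of $\Gamma_\infty$ as the origin, with inner normal $e_d$. Then $\nabla w_\infty=x_d^+e_d+o(|x|)$. Fix a small $\ell=\ell(d)\in(0,1)$. For $e\in S_\ell$ we have $e\cdot e_d\ge\ell/2$, and so in $B_{2\rho}$
\[
\frac{2\rho}\ell\,\partial_ew_\infty-w_\infty\ge\rho x_d^+-\tfrac12(x_d^+)^2-o(\rho^2)\ge-o(\rho^2).
\]
Fix a small $\rho$, and apply Lemma \ref{L:alt} to
\[
F=\frac{2\rho}\ell\,\partial_ew-\frac{w(t)-w(t-h)}h,\qquad0<h<1 .
\]
This is allowed for large $t$, because $w(t)\to w_\infty$ in $C^1$, while the difference quotient is subcaloric, vanishes where $w=0$, and tends to zero uniformly. Letting $h\to0$, we find $T$ such that
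\[
\frac{2\rho}\ell\,\partial_ew\ge w+p\quad\text{in }[T,\infty)\times B_\rho,\qquad e\in S_\ell .
\]
So near the origin $\Omega(t)=\{x_d>\psi(t,x')\}$, with $|\nabla\psi|\le\ell$ and $|\psi_t|\le2\rho/\ell$. The caloric functions $\partial_iw$ and $p$ are uniformly bounded and vanish continuously on the graph. By \eqref{E:nondeg} and cone monotonicity, $\partial_dw\ge cw\ge c(x_d-\psi)^2$ near the origin, uniformly in $t$.

The quotients $-\partial_iw/\partial_dw$, $i<d$, and $-p/\partial_dw$ are the first derivatives of the functions whose graphs are the level sets $\{w=s\}$. These functions converge to $\psi$ as $s\downarrow0$. The first part of (R3) therefore bounds $\psi$ in $C^{3/2}_{\rm par}$, uniformly in time. The Hopf lemma in such domains gives $\partial_dw\ge c(x_d-\psi)$. Each application of the second part of (R3) now gains one derivative. Hence for every $k$, $\psi$ is bounded in $C^k$ near $x'=0$, uniformly for large $t$.

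Cover $\Gamma_\infty$ by finitely many such neighborhoods. Schauder estimates and \eqref{E:upper} give $\|p(t)\|_{C^k}\le C_ke^{-\lambda t}$. Integrating $\psi_t=-(1+|\nabla\psi|^2)^{1/2}|\nabla p|$ over $(t,\infty)$ completes the proof of (d).
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Let $z\in\Gamma$ and $B=B_R(z)$, and work in the chart at $z$. We claim that
\begin{equation}\label{E:conecond}
x\in B\setminus\Omega(t)\quad\Longrightarrow\quad(x-\Co_{L'})\cap B\cap\Omega(t)=\emptyset .
\end{equation}
Let $t<\infty$ and $e\in S_{L'}$. Suppose that the ray $x-se$, $s\ge0$, meets $\Omega(t)\cap B$, and let $s_0$ be the infimum of the corresponding $s$. Then $x-s_0e\in\Gamma(t)\cap B$. By Proposition \ref{P:cone}, the ray stays outside $\Omega(t)$ slightly beyond $s_0$, a contradiction. The case $t=\infty$ follows by taking the union over $t$.

The set $B\setminus\Omega(t)$ is relatively closed, and it is nonempty by Lemma \ref{L:basic}(iv). So \eqref{E:conecond} says that $\Omega(t)$ agrees in $B$ with the epigraph of the $L'$-Lipschitz function
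\[
x'\mapsto\sup\{y_d-L'|x'-y'|:\ y\in B\setminus\Omega(t)\}.
\]
Together with Lemma \ref{L:basic}, this proves (a). Proposition \ref{P:decay} gives the rest.\qed

\subsection{Proof of Theorem \ref{T:hot}}
As above, it suffices to prove \eqref{E:conecond}. We use an approximate form of the reflection method of \cite{Ma,DMW}.

Scale so that $R=1$, and put $\mu=2/L'$, so that $(N+1)\mu^2=1/(64d)$. Fix $z\in\Gamma$ and $e\in S_{L'}$. We have $|\Delta w|\le N+1$ and $\|\Delta w(t)\|_{L^1}\le2m$. By \eqref{E:riesz} and Lemma \ref{L:basic}(iv), both $|\nabla w|$ and $w$ are as small as we wish in $B_4(z)$, at all times, if $m_0$ is small.

Take any point of $\Gamma\cap B_3(z)$ as the origin. Write $y=-x\cdot e$ and $x^*=x+2ye$. Since $L\le\mu/2$ and $|e-e_d|\le\mu/2$, every $x\in B_1$ with $y>\mu|x|$ satisfies $x\notin\Omega$ and $x^*\in\Omega$. On the half balls $B_r^+=B_r\cap\{y>0\}$, $r\le1$, consider
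\[
V(t,x)=(1+y)\,w(t,x)-w(t,x^*).
\]
It vanishes for $t=0$ and for $y=0$. Where $V>0$ we have $w(t,x)>0$, and so in $B_r^+$
\[
(\partial_t-\Delta)V=(1+y)f(x)+2\partial_ew(t,x)-(w_t-\Delta w)(t,x^*)\le-\tfrac12+2(N+1)\chi_{\{y\le\mu r\}} .
\]

Suppose that $V\le r^2/(16d)$ in $B_r^+$ at all times. This is true for $r=1$. Let $x_1\in B^+_{r/2}$ and $b(y)=(N+1)\big(\mu^2r^2-((\mu r-y)^+)^2\big)$. The function
\[
V-b(y)-\frac{|x-x_1|^2}{4d}
\]
is subcaloric in $\{V>0\}\cap\big((0,\infty)\times B_r^+\big)$ and nonpositive on the parabolic boundary of this set. Hence
\[
V(t,x_1)\le(N+1)\mu^2r^2=\frac{(r/2)^2}{16d}.
\]
By induction, $V\le C|x|^2$. Differentiating at the origin in the direction $-e$ gives $w-2\partial_ew\le0$ there. Thus $2\partial_ew\ge w$ on $\Gamma\cap B_3(z)$.

Now let $x_1\in B_1(z)\setminus\overline\Omega$. The function $2\partial_ew-w+|x-x_1|^2/(2d)$ is caloric in the part of $\{w>0\}$ where $x\in B_1(x_1)\setminus\overline\Omega$. It is nonnegative on $\Gamma$, on $\{w=0\}$, and, by smallness, on $\partial B_1(x_1)$. So $\partial_ew\ge0$ in $B_1(z)\setminus\Omega$. In $B_1(z)$, a ray $x-se$ that starts outside $\Omega$ stays outside $\Omega$. This proves \eqref{E:conecond}.\qed

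\section{Necessity of the hypotheses}\label{S:sharp}

\subsection{Proof of Theorem \ref{T:converse}}
We may assume $\epsilon\le1$. Let $W$ solve \eqref{E:obstacle} for the domain $B_1$ and the datum $\epsilon\chi_{B_1}$. By Lemma \ref{L:move}, there is $c_0\in(0,1)$ with $W(1,\cdot)\ge c_0$ in $B_{1+c_0}$. Choose $\sigma\in(0,|B_1|)$ so small that
\[
2\int_0^1\min\{1,\sigma s^{-d/2}\}\,ds<c_0 .
\]
Call a ball $B_\rho(a)$ \emph{good} if $|B_\rho(a)\setminus\Omega|<\sigma\rho^d$. Good balls meet $\Omega$.

\emph{Claim.} There is $K=K(d,\epsilon)$ with the following property. Let $B_\rho(a)$ be good, and let $B$ contain $B_{(1+c_0)\rho}(a)$ and $B^*=B_{(1+c_0)\rho}(a+K\rho e_d)$. Then every ball in $B^*$ of radius at least $\rho/2$ is good.

Rescale so that $B_\rho(a)=B_1$. Choose a datum $p_0\in C_c^\infty(\Omega\cap B_1)$ with $p_0\le\epsilon$ and $p_0=\epsilon$ on $B_1\setminus X$, where $|X|<\sigma$. Then $f+2\chi_X\ge\epsilon\chi_{B_1}-\chi_{\R^d\setminus B_1}$. By comparison, $w+2I_t\chi_X\ge W$. Our choice of $\sigma$ now gives $B_{1+c_0}\subset\Omega(1)$, and the graph hypothesis gives $B^*\subset\Omega(1)$.

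For $K\ge4$, test \eqref{E:slice} with a cutoff $\zeta\ge0$ that equals $1$ on $B^*$ and is supported in $B_3(Ke_d)$. This yields
\[
|B^*\setminus\Omega|\le\int w(1)\,\Delta\zeta\le C\sup_{B_3(Ke_d)}I_1\chi_{B_1}.
\]
The right-hand side is below $2^{-d}\sigma$ if $K$ is large, which proves the claim.

Let $x\in\Omega$ and $\xi=(\xi',0)\ne0$ be so close to $0$ that all the balls below lie in $B$. Put $\rho=2|\xi|$. For large $n$, the ball of radius $(1+c_0)^{-n}\rho$ about $x$ lies in $\Omega$, so it is good. Applying the claim $n$ times, we find a good ball $B_\rho(x+se_d)$ with $0\le s\le K\rho/c_0$. One more application shows that $B_{\rho/2}(x+\xi+(s+K\rho)e_d)$ is good.

Now keep moving upwards, halving the radius at each step. The resulting good balls shrink to the point $x+\xi+(s+2K\rho)e_d$, which therefore lies in $\overline\Omega$. Hence
\[
\gamma(x'+\xi')\le x_d+2K(2+c_0^{-1})|\xi'| .
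\]
Let $x_d\downarrow\gamma(x')$ to conclude.\qed

\subsection{Formation of singularities}

\begin{lemma}\label{L:island}
Let $B$ be a ball and $0<t_1<t_2$. Suppose that $\overline B\setminus\Omega(t_1)$ is a nonempty subset of $B\setminus\overline\Omega$, and that $\overline B\subset\Omega(t_2)$. Then there is a singular point.
\end{lemma}

\begin{proof}
The compact sets $\overline B\setminus\Omega(t)$ decrease. Since $w$ is continuous, there is a last time $t_*\in[t_1,t_2)$ at which this set is nonempty. A boundary point $x_*$ of that last set lies in $\Gamma(t_*)\setminus\Gamma$. For $t>t_*$, the whole neighborhood $B$ of $x_*$ lies in $\Omega(t)$. So $(t_*,x_*)$ is not regular.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sharp}]
(i) The convex hull of $\Omega$ is open and is not contained in $\overline\Omega$. After a translation, $0\notin\overline\Omega$, and $0$ is interior to the convex hull of finitely many points $a_i\in\Omega$. Then $\max_ix\cdot a_i\ge c|x|$ for all $x$. So there are $\sigma>0$ and $\tau_1\in(0,1)$ with
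\[
\overline B_\sigma\cap\overline\Omega=\emptyset,\qquad\partial B_\sigma\subset\bigcup_iB_{\sqrt{\tau_1}|a_i|}(a_i).
\]
Let $\phi_T$ be a smooth probability density supported in $B_T$, and put $p_0=\sum_ie^{|a_i|^2/(4T)}\phi_T(\cdot-a_i)$. For fixed $\tau>0$, the formula for the heat kernel gives
\[
\lim_{T\to0}4T\log I_{\tau T}p_0(x)=\max_i\big(|a_i|^2-\tau^{-1}|x-a_i|^2\big)\quad\text{uniformly on }\overline B_\sigma .
\]
For $\tau=\tau_1$ the limit is positive on $\partial B_\sigma$ and negative near $0$. For $\tau=4$ it is positive on $\overline B_\sigma$. Recall that $I_tp_0-t\le w(t)\le I_tp_0$. For small $T$ we conclude that $\partial B_\sigma\subset\Omega(\tau_1T)$ and $\overline B_\sigma\subset\Omega(4T)$, and, by \eqref{E:nondeg}, that $0\notin\Omega(\tau_1T)$. Lemma \ref{L:island} applies.

This argument uses only that $\Omega$ contains the support of $p_0$ and that $\overline\Omega$ misses $\overline B_\sigma$. So the same datum works for every domain with these two properties. The configuration can also be dilated without changing $\|p_0\|_{L^\infty}$.

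(ii) Apply (i) to $\{x_d>-L|x'|\}\cap B_1$ and shrink the configuration towards the vertex. This gives a finite $N(L)$. We now show that any given $\epsilon\in(0,1)$ serves as $N(L)$ when $L$ is large.

After an arbitrarily large dilation, $\Omega$ agrees with $\{x_d>-L|x'|\}$ in $B_L$. Let $Y=B_4\setminus B_2$ and $p_0=\epsilon\chi_{\Omega\cap Y}$. The complement of $\Omega$ lies in $\{L|x_1|\le|x_d|\}\cup\{|x|\ge L\}$. Therefore $e^{s\Delta}\chi_{\R^d\setminus\Omega}\le C/(L\sqrt s)$ on $\overline B_3$ for $s\le1$. Lemma \ref{L:basic}(i) gives
\[
\epsilon I_t\chi_Y-C\sqrt t/L\le w(t)\le I_t\chi_Y\quad\text{on }\overline B_3,\qquad t\le1 .
\]
For large $L$ it follows that $\partial B_3\subset\Omega(1/L)$ and $\overline B_3\subset\Omega(1)$. The ball $B_{1/(2L)}(-e_d)$ misses $\Omega$, and $w(1/L)\le Ce^{-cL}$ on it. So $-e_d\notin\Omega(1/L)$ by \eqref{E:nondeg}. Finally, $B_L\setminus\Omega$ is convex, so Lemma \ref{L:move} gives $\overline\Omega\cap\overline B_3\subset\Omega(1/L)$. Lemma \ref{L:island} applies with $B=B_3$.

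(iii) Let $\phi\not\equiv0$ be smooth and supported in $\{|x'|<1\}$, with $0\le\phi\le1$. For $k\ge2$, apply (i) to $\{x_d>\phi(x')/k\}\cap B_2$, keeping the ball used in that construction inside $B_2$. Let $N_k$ be the maximum of the resulting datum. Put $r_k=8^{-k}e^{-N_k}$ and
\[
\gamma(x')=\sum_{k\ge2}\frac{r_k}k\,\phi\Big(\frac{x'-2^{-k}e_1}{r_k}\Big).
\]
The balls $B_{2r_k}(2^{-k}e_1)$ are disjoint, and the series converges in $C^1$. Let $\Omega$ be a bounded $C^1$ domain that agrees with the epigraph of $\gamma$ in $B_1$. The $k$th datum, rescaled into $B_{2r_k}(2^{-k}e_1)$, produces a singular point. Its $L^q$ norm is at most $CN_kr_k^{d/q}\le C_q8^{-kd/q}$.

(iv) Fix $\ell\in(\ell_*,L)$ and let $H=x_d^2-\ell^2|x'|^2$. Then $\Delta H$ is a negative constant. Let $\zeta\ge0$ be homogeneous of degree zero, smooth away from $0$, equal to $1$ on $\Co_L$, and supported in $\Co_\ell$. For small $c_1>0$, the function $\bar w=c_1\zeta H\ge0$ is $C^{1,1}$ and satisfies $|\Delta\bar w|\le1$. If $p_0\le c_1|\Delta H|$, then $-\Delta\bar w\ge f$ in $B_r$.

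As $\|p_0\|_{L^\infty}\to0$, Lemma \ref{L:basic}(iv) and (v) show that $w_\infty\to0$ uniformly and that its support shrinks to $\overline\Omega$. Since $\bar w\ge c$ near $\Co_L\cap\partial B_{r/2}$, we have $w\le\bar w$ on $\partial B_{r/2}$ for small data. By comparison, $w\le\bar w$ in $B_{r/2}$ at all times. Hence $w_\infty(0)=0$.
\end{proof}

\end{document}
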